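# Stokes systems with measurable viscosity: no regularity beyond the energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of the set of all Stokes flows with positive scalar viscosity. It consists of all continuous divergence-free paths with nonincreasing energy. This holds in divergence form in every dimension $n\ge2$, and in non-divergence form for $n=3$ with enstrophy in place of energy. Such paths are also limits of Navier–Stokes flows for $n=2,3$. Iterating the construction gives viscosities between two positive constants whose solutions blow up almost as fast as the energy inequality permits, and generic solutions are nowhere locally bounded. In particular, the Krylov–Safonov theorem fails for Stokes systems, the De Giorgi–Nash theorem fails for the eddy current equations, and planar Navier–Stokes flows with such viscosities can blow up from small smooth data.

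## 1. Introduction

Let $\nu(x,t)$ be a positive scalar function, $x\in\mathbb R^n$, $n\ge2$. This paper concerns the Stokes system in divergence form,
$$u_t-\operatorname{div}(\nu\,\mathcal Eu)+\nabla\pi=0,\qquad \operatorname{div}u=0,\tag{1.1}$$
where $\mathcal Eu$ is either $Du$ or $Du+(Du)^T$, and the Stokes system in non-divergence form,
$$u_t-\nu\Delta u+\nabla\pi=0,\qquad \operatorname{div}u=0.\tag{1.2}$$
Along with them we treat the Navier–Stokes system
$$u_t+u\cdot\nabla u-\operatorname{div}(\nu\,\mathcal Eu)+\nabla\pi=0,\qquad \operatorname{div}u=0,\tag{1.3}$$
and, for $n=3$, the eddy current (quasi-static Maxwell) system
$$v_t+\operatorname{curl}(\nu\operatorname{curl}v)=0,\qquad \operatorname{div}v=0,\tag{1.4}$$
which is also the vorticity equation of (1.2).

For scalar equations, ellipticity alone gives Hölder continuity, by the theorems of De Giorgi–Nash and Krylov–Safonov. When the viscosity of a fluid depends on the flow, ellipticity is often all that is known about it in advance. It is therefore a basic question what ellipticity alone gives for (1.1) and (1.2). We show that, as the ellipticity ratio grows, only the energy inequality survives.

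The mechanism is the following. A very large viscosity on an open set freezes the fluid into rigid pieces that slide along each other. We arrange the pieces so that they have exactly one degree of freedom, which is close to a prescribed field. A short pulse of viscosity then acts as the orthogonal projection onto a line. Projections onto slowly turning lines rotate a vector with almost no loss, so a purely dissipative equation can shrink an eddy while keeping its energy. One such step, repeated at all scales, produces a singularity. For (1.2), a single long closed wire takes the place of the rigid pieces.

The known interior $L_p$ theory for all $p$ requires regularity of the coefficients in $x$. Dong and Phan [7] proved a priori estimates under small mean oscillation in $x$. Dong, Li and Wang [8] proved interior $L_p$ regularity in both forms under Hölder continuity in $x$, and Dong and Kwon [6] weakened this to small mean oscillation. For measurable coefficients, Kaplický and Wolf [13] obtained $Du\in L_p$ for some $p>2$. Kang, Kim and Minut [12] proved that solutions of (1.4) are Hölder continuous when $\nu$ is measurable in $x$ and either independent of $t$ or suitably regular in $t$; see also [11]. To our knowledge, the case of a coefficient measurable in both variables has remained open.

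Singular solutions of general parabolic systems were constructed by Stará and John [18] for $n\ge3$, by Mooney [15, 16] for $n\ge2$, and by Auscher, Egert and Kosmala [2] for $n=1$. The examples in [16] already reach the rates allowed by the energy. In those works the coefficients couple the components of the solution. Here the coefficient is one real scalar function, and all coupling comes from the fixed structure of the equations.

We borrow two ideas. High-contrast structures were used to realize prescribed quadratic forms in three-dimensional elasticity by Camar-Eddine and Seppecher [3]; the incompressible constructions needed here are given in full. The lossless rotation of a vector by many projections is due to von Neumann [17]; see also [1].

A *viscosity* is a measurable function lying between two positive constants. It is *smooth* if all its derivatives are bounded. For $K>1$, let $\mathcal N_K$ be the set of viscosities on $\mathbb R^n\times(-1,0)$ satisfying

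$(\mathbf H)$ Ellipticity: $\quad 1\le\nu\le K$.

With local convergence in measure, $\mathcal N_K$ is a complete metric space. Let $H$ be the space of divergence-free fields in $L_2(\mathbb R^n)$, with norm $\|\cdot\|$. Solutions of the linear systems are the unique energy solutions of the Cauchy problem, recalled in Section 2.

Our results for the divergence form are the following.

**Theorem 1.1.** *Let $n\ge2$ and $U\in C([0,1];H)$.*

*(i) The function $\|U(t)\|$ is nonincreasing if and only if, for every $\varepsilon>0$, there is a smooth viscosity for which the solution of (1.1) with $u(0)=U(0)$ satisfies*
$$\sup_{0\le t\le1}\|u(t)-U(t)\|\le\varepsilon.\tag{1.5}$$

*(ii) Let $n=2$ or $3$, and let $\|U(t)\|$ be nonincreasing. For every $\varepsilon>0$ there is a smooth viscosity such that (1.5) holds for every Leray solution of (1.3) with $u(0)=U(0)$.*

**Theorem 1.2.** *Let $n\ge2$ and $0<\sigma<\frac12$. There is $K=K(n,\sigma)$ with the following properties.*

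*(i) There are $\nu\in\mathcal N_K$, of class $C^\infty$ away from $(0,0)$, and a divergence-free $u_0\in C_c^\infty(\mathbb R^n)$ such that the solution of (1.1) with $u(-1)=u_0$ is smooth for $t<0$ and satisfies*
$$\frac1{|Q_r|}\int_{Q_r}|D^ju|\ge c\,r^{\sigma-\frac n2-j},\qquad j=0,1,\tag{1.6}$$
*for some $c>0$ and all small $r$. If $n=2$, the same holds for (1.3) with datum $\varepsilon u_0$, for every small $\varepsilon>0$.*

*(ii) For a residual set of pairs $(\nu,u(-1))\in\mathcal N_K\times H$, the solution of (1.1) satisfies $D^ju\notin L_p(Q)$ for every nonempty open $Q\subset\mathbb R^n\times(-1,0)$, whenever $j\in\{0,1\}$ and $\frac{n+2}p<\frac n2+j-\sigma$.*

For the non-divergence form, let $\dot V$ be the space of divergence-free $u\in L_6(\mathbb R^3)$ with norm $\|Du\|<\infty$. Solutions of (1.2) are strong: $u$ is continuous in time with values in $\dot V$, and $u_t,D^2u,\nabla\pi\in L_2$.

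**Theorem 1.3.** *Let $n=3$. Theorems 1.1(i) and 1.2 hold with (1.4) in place of (1.1). For (1.2) we have the following.*

*(i) A path $U\in C([0,1];\dot V)$ is a uniform limit in $\dot V$ of solutions with smooth viscosities if and only if $\|DU(t)\|$ is nonincreasing.*

*(ii) For $0<\sigma<\frac12$ there are $K=K(\sigma)$, a viscosity $\nu\in\mathcal N_K$ of class $C^\infty$ away from $(0,0)$, and a solution with $u(-1)\in C_c^\infty$, smooth for $t<0$, such that*
$$\frac1{|Q_r|}\int_{Q_r}|D^ju|\ge c\,r^{\sigma-\frac12-j},\qquad j=0,1,2,\tag{1.7}$$
*for some $c>0$ and all small $r$. In particular, $u$ is unbounded.*

*(iii) For a residual set of pairs $(\nu,u(-1))\in\mathcal N_K\times\dot V$, we have $D^ju\notin L_p(Q)$ for every nonempty open $Q$, whenever $j\in\{0,1,2\}$ and $\frac5p<\frac12+j-\sigma$.*

**Remark 1.4.** (i) Let $F$ be a lower semicontinuous functional on $H$ that is nonincreasing along all solutions of (1.1). Theorem 1.1 gives $F(b)\le F(a)$ whenever $\|b\|\le\|a\|$, so $F$ is a function of the energy. For the scalar heat equation, in contrast, every $L_p$ norm is nonincreasing.

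(ii) The exponents are optimal, since the energy inequality gives the reverse of (1.6) and (1.7) with $\sigma=0$. By [13], the constant in Theorem 1.2 must tend to infinity as $\sigma\to0$. Our proof gives no explicit value of $K$, and in Theorem 1.1 the ratio $\sup\nu/\inf\nu$ depends on $U$ and $\varepsilon$.

(iii) Dimension three is the lowest possible in Theorem 1.3. For $n=2$, the vorticity of a solution of (1.2) solves $\omega_t=\operatorname{div}(\nu D\omega)$ and is Hölder continuous by De Giorgi–Nash. Adding dummy variables to (1.7) gives unbounded local strong solutions for all $n\ge3$.

Section 2 sets up a common framework for the three linear systems. Section 3 proves Theorems 1.1 and 1.2, and Section 4 proves Theorem 1.3.

**Notations.**

- $B_r=\{|x|<r\}$, $Q_r=B_r\times(-r^2,0)$, and $B$ is any open ball.
- $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L_2(\mathbb R^n)$, and $V=H\cap W_2^1(\mathbb R^n)$.
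- $\mathcal S(\Omega)$ is the set of divergence-free fields in $C_c^\infty(\Omega)$.
- $P_X$ is the orthogonal projection onto $X$, and $\mathbb P=P_H$ is the Leray projection.

## 2. Preliminary

Let $\mathcal Dv$ be one of
$$Dv,\qquad 2^{-1/2}\big(Dv+(Dv)^T\big),\qquad \operatorname{curl}v\quad(n=3).$$
In each case $\mathcal D^*\mathcal Dv=-\Delta v$ and $\|\mathcal Dv\|=\|Dv\|$ for $v\in V$. The systems (1.1) and (1.4) take the form
$$v_t+A_\nu v=0,\qquad \langle A_\nu v,w\rangle=\int\nu\,\mathcal Dv\cdot\mathcal Dw\quad(v,w\in V).\tag{2.1}$$

We use the standard theory of such equations [4]. Each datum in $H$ gives a unique solution in $C_tH\cap L_{2,t}V$, and the solution operators are contractions on $H$. Smooth viscosities preserve Sobolev regularity of every order. If $\nu=\nu(x)$, then $A_\nu$ is self-adjoint and nonnegative. Replacing $\nu(x,t)$ by $s^{-1}\nu(x,t/s)$ replaces $v(t)$ by $v(t/s)$.

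**Lemma 2.1.** *Let $\nu_k\to\nu$ locally in measure, with common positive upper and lower bounds, and let the data converge in $H$. Then the solutions converge in $C_tH\cap L_{2,t}V$.*

**Proof.** Apply the energy estimate to $v_k-v$. The source term is controlled by $(\nu-\nu_k)\mathcal Dv$, which tends to zero in $L_2$ by dominated convergence. ∎

**Definition 2.2.** A *pulse in $B$ of duration $s$* is an operator $e^{-sA_\nu}$ with $\nu=\nu(x)\ge1$ and $\nu-1\in C_c^\infty(B)$. A closed subspace $X\subset H$ is *attainable in $B$* if $P_X$ is a strong limit of pulses in $B$ whose durations tend to zero.

If the $X_k$ are attainable and $P_{X_k}\to P_X$ strongly, then $X$ is attainable, by a diagonal argument. For open $\Omega$ and $\phi\in H$, put
$$N(\Omega)=\{v\in H:\mathcal Dv=0\text{ in }\Omega\},\qquad X_\phi=\mathbb R\phi+N(B).$$

**Lemma 2.3.** *For every open $\Omega\subset B$, the space $N(\Omega)$ is attainable in $B$.*

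**Proof.** Let $d=\operatorname{dist}(\cdot,\Omega^c)$. Choose a smooth $\chi_k\ge0$, supported in $\{d>1/k\}$ and equal to $1$ on $\{d\ge2/k\}$. Let $S_k$ be the pulse of duration $k^{-3}$ with $\nu=1+k^4\chi_k$, and set
$$q_k(w)=\int(k^{-3}+k\chi_k)|\mathcal Dw|^2.$$
The spectral theorem gives $\|S_kw-w\|^2\le q_k(w)$ and $q_k(S_k^2w)\le\|w\|^2$.

If $v\in N(\Omega)$, its mollification $v_k$ at radius $1/k$ satisfies $q_k(v_k)\le C\|v\|^2/k$. Hence $S_kv\to v$. For any $v\in H$, the second inequality shows that all weak limit points of $S_k^2v$ lie in $N(\Omega)$. So if $v\perp N(\Omega)$, then $\|S_kv\|^2=\langle S_k^2v,v\rangle\to0$. ∎

**Lemma 2.4.** *Let $\phi\in H\setminus N(B)$. The space $X_\phi$ is attainable in $B$ in each of the following cases.*

*(i) There are open sets $\Omega_k\subset B$ and fields $\phi_k\in N(\Omega_k)$ with $\phi_k\to\phi$, and every weak subsequential limit of fields $v_k\in N(\Omega_k)$ lies in $X_\phi$.*

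*(ii) There are $\phi_k\to\phi$ such that every $X_{\phi_k}$ is attainable in $B$.*

**Proof.** (i) Let $P_k=P_{N(\Omega_k)}$. Since $N(B)\subset N(\Omega_k)$, we have $P_kv\to v$ for $v\in X_\phi$. For $v\perp X_\phi$ we have $\|P_kv\|^2=\langle P_kv,v\rangle\to0$.

(ii) The components of $\phi_k$ orthogonal to $N(B)$ converge to that of $\phi$, which is nonzero. Hence $P_{X_{\phi_k}}\to P_{X_\phi}$. ∎

We also need three classical facts.

**Lemma 2.5.** *(i) There is a linear map $\mathcal L:V\to V$ such that $\mathcal Lv$ is supported in $\overline{B_2}$, $v-\mathcal Lv$ is constant in $B_1$, and $\|D\mathcal Lv\|\le C\|Dv\|$.*

*(ii) Let $\gamma\subset\mathbb R^3$ be compact. Suppose $f:\gamma\to\mathbb R$ and $E:\gamma\to\mathbb R^3$ satisfy*
$$|E(x)-E(y)|\le M|x-y|,\qquad |f(x)-f(y)-E(y)\cdot(x-y)|\le M|x-y|^2.$$
*Then $f$ has a $C^{1,1}$ extension to $\mathbb R^3$ with $Df=E$ on $\gamma$ and $\operatorname{Lip}(Df)\le CM$, where $C$ is absolute.*

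*(iii) Let $n\le3$, let $\nu$ be smooth, and let $u$ be a Leray solution of (1.3), that is, a weakly continuous weak solution satisfying the energy inequality from time $0$. Let $w$ be Lipschitz in time with values in $H\cap W^4_2$, and put $R=w_t+A_\nu w+\mathbb P(w\cdot\nabla w)$. Then*
$$\sup_{[0,1]}\|u-w\|\le\Big(\|u(0)-w(0)\|+\int_0^1\|R\|\,dt\Big)\exp\int_0^1\|Dw\|_\infty\,dt.$$

For (i), subtract from $v$ its mean over $B_2$, cut off, and correct the divergence in $B_2\setminus\overline{B_1}$ by Bogovskii's operator [9]. Part (ii) is the Whitney–Glaeser theorem [10]. Part (iii) is the usual weak–strong stability estimate [5]. Its proof is unchanged, because the viscous term of $u-w$ has a favorable sign.

## 3. Stokes systems in divergence form

In this section $\mathcal D$ is the full or the symmetric gradient. An affine field $R$ with $\mathcal DR=0$ is called *rigid*. Elements of $N(\Omega)$ are rigid on each component of $\Omega$. Both theorems rest on the following proposition.

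**Proposition 3.1.** *For every nonzero $\phi\in\mathcal S(B)$, the space $X_\phi$ is attainable in $B$.*

We approximate $\phi$ by piecewise constant fields, differently for $n=2$ and $n\ge3$. In both cases we use that a piecewise affine divergence-free field has continuous normal component across flat interfaces.

Fix a closed ball $B'\subset B$ containing the support of the potential of $\phi$ introduced below. Take a fine regular triangulation of $\mathbb R^n$, equilateral if $n=2$. Let $Y$ be the set of vertices of the simplices meeting $B'$, and let $\lambda_z$, $z\in Y$, be the piecewise affine hat functions. Let $\mathcal T$ be the set of closed simplices with a vertex in $Y$. Then $Y$ is connected by edges, and $\bigcup\mathcal T\subset B$.

**Lemma 3.2.** *Let $n=2$. Every nonzero $\phi\in\mathcal S(B)$ is a limit in $H$ of fields $\tilde\phi$ such that $X_{\tilde\phi}=N(\Omega)$ for some open $\Omega\subset B$.*

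**Proof.** The stream function of $\phi$ lies in $C_c^\infty(B)$. Approximate it in $W^1_2$ by $\psi=\sum_{z\in Y}c_z\lambda_z$. The jump of $D\psi$ across a given edge of $\mathcal T$ is a nonzero linear function of $(c_z)$. After a small change of the coefficients, all these jumps are nonzero. The creases of $\psi$ then form a connected graph.

We put a small pyramid on each vertex of this graph. Let $g(x)=L\max(|x\cdot e|,|x\cdot e^\perp|)$, where $|e|=1$, the ridges of $g$ are parallel to no edge of $\mathcal T$, and $g(x)\ge2\operatorname{Lip}(\psi)|x|$. Near each vertex $z$ of $\mathcal T$, replace $\psi$ by
$$\max\{\psi(x),\ \psi(z)+\kappa-g(x-z)\}.$$
Call the result $\tilde\psi$, and put $\tilde\phi=D^\perp\tilde\psi$. Then $\|D\tilde\psi-D\psi\|=O(\kappa)$ as $\kappa\to0$.

Near $z$, the function $G(x)=\psi(x)-\psi(z)+g(x-z)$ is piecewise linear, homogeneous of degree one about $z$, and positive away from $z$. The modified region is bounded by the closed polygon $\{G=\kappa\}$, across which $D\tilde\psi$ jumps by $DG\ne0$. At each corner of this polygon exactly three creases meet: two sides, and either an old edge or a ridge of the pyramid. Let $\Gamma$ be the union of the creases of $\tilde\psi$. Any two edges of $\Gamma$ are linked by a chain of such triple junctions.

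Clearly $X_{\tilde\phi}\subset N(B\setminus\Gamma)$. Conversely, let $v\in N(B\setminus\Gamma)$. Its jump across an edge $\ell$ is a rigid field whose normal component vanishes along $\ell$. Such a field is a constant tangent vector, so
$$[v]_\ell=t_\ell[\tilde\phi]_\ell$$
for some number $t_\ell$. At a triple junction, the three jumps of $\tilde\phi$ span $\mathbb R^2$ and sum to zero. The jumps of $v$ also sum to zero, so the three numbers $t_\ell$ agree. Thus all $t_\ell$ equal one number $t$. The field $v-t\tilde\phi$ has no jumps and is therefore rigid in $B$. ∎

**Lemma 3.3.** *Let $n\ge3$. Every nonzero $\phi\in\mathcal S(B)$ is a limit in $H$ of fields $\tilde\phi$ such that $X_{\tilde\phi}$ is attainable in $B$.*

**Proof.** *Step 1: nonzero fluxes.* By the Poincaré lemma with compact support, $\phi=\operatorname{div}\Psi$ for an antisymmetric matrix field $\Psi\in C_c^\infty(B)$. Interpolating $\Psi$, we approximate $\phi$ by
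$$\phi'=\sum_{z\in Y}C_zD\lambda_z,\qquad C_z^T=-C_z.$$
This field is divergence-free, equals a constant $\phi_T$ on each $T\in\mathcal T$, and vanishes elsewhere.

If a facet has a vertex $z\in Y$, then $D\lambda_z$ is not normal to it. The flux through that facet is therefore a nonzero linear function of $(C_z)$. After a small perturbation, all these fluxes are nonzero. Then every $\phi_T$ is nonzero, and any two simplices of $\mathcal T$ are joined by a chain of facets with nonzero flux.

*Step 2: guides.* For $T\in\mathcal T$, choose orthonormal coordinates $y$, centered inside $T$, with $\phi_T=|\phi_T|e_1$. Let $W_T=\{|y|_\infty<\kappa\}$ be a small cube inside $T$, and put
$$g_T=\big(\kappa-\max(|y_1|,|y_2|)\big)\mathbf 1_{W_T}.$$
Add to $\phi'$ the divergence-free fields $|\phi_T|(D_2g_T,-D_1g_T,0,\dots,0)$, and call the sum $\tilde\phi$. Then $\tilde\phi\to\phi'$ as $\kappa\to0$. The planes $y_1=\pm y_2$ cut $W_T$ into four prisms, on each of which $\tilde\phi$ is constant. It vanishes on the prism
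$$\Pi_T=W_T\cap\{y_2>|y_1|\}.$$

Let $\Gamma$ be the union of the boundaries of the simplices of $\mathcal T$ and of all the prisms. The prisms $\Pi_T$ and the components of $B\setminus\bigcup\mathcal T$ will be called *resting cells*. We claim:

$(*)$ If $w$ is divergence-free in $B$, rigid on each component of $B\setminus\Gamma$, and zero on the resting cells, then $w=t\tilde\phi$ for some $t$.

Write $w=a+My$ on $T\setminus\overline{W_T}$, with $M$ antisymmetric. For each $j\ge2$, this region touches $\Pi_T$ along a piece of $\{y_j=\kappa\}$, so $w_j=0$ there. Hence the $j$th row of $M$ and the number $a_j$ vanish. It follows that $M=0$ and $w=t_T\phi_T$ on $T\setminus\overline{W_T}$. By Step 1, all $t_T$ equal one number $t$.

Now $w-t\tilde\phi$ vanishes outside the cubes and on $\Pi_T$. By the same argument, on each remaining prism it is a constant multiple of $e_1$ or of $e_2$. Continuity of the normal component across $y_1=\pm y_2$, starting from $\Pi_T$, forces these constants to vanish. This proves $(*)$.

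*Step 3: joining the resting cells by rods.* One resting cell contains a closed spherical shell $b_0$ surrounding $\bigcup\mathcal T$. In each of the finitely many others, choose a closed ball $b_i$, with centers on distinct lines $\ell_i=\{x'=x_i'\}$, where $x=(x',x_n)$. Every $\ell_i$ meets $b_0$.

Let $0\le\chi\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $k$, define
$$\Phi_k(x)=\big(x_i'+\chi(k|x'-x_i'|)(x'-x_i'),\ x_n\big)$$
within distance $2/k$ of $\ell_i$, and $\Phi_k(x)=x$ elsewhere. Let $\tilde\phi^k$ be the mollification of $\tilde\phi$ at radius $1/k$, and put
$$\phi_k=\operatorname{adj}(D\Phi_k)\,\tilde\phi^k\circ\Phi_k.$$
By Piola's identity, $\phi_k$ is divergence-free. These fields are uniformly bounded, supported in $B$, and converge almost everywhere to $\tilde\phi$. Hence they converge in $H$. Within distance $1/k$ of $\ell_i$, the matrix $D\Phi_k$ has rank $1\le n-2$, so $\phi_k=0$ there. For large $k$, $\phi_k$ also vanishes near every $b_i$.

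Let $\Omega_k$ be the interior of $\{x\in B:D\phi_k(x)=0\}$, so that $\phi_k\in N(\Omega_k)$. For large $k$, it contains any given compact subset of $B\setminus(\Gamma\cup\bigcup\ell_i)$. It also contains the connected set $\bigcup_{i\ge0}b_i\cup\bigcup_{i\ge1}(\ell_i\cap B)$.

Suppose $v_k\in N(\Omega_k)$ and $v_k\rightharpoonup v$ along a subsequence. Finitely many lines do not disconnect a domain when $n\ge3$, so $v$ is rigid on each component of $B\setminus\Gamma$. Each $v_k$ equals a single rigid field on $\bigcup b_i$. Therefore $v$ equals a single rigid field $R$ on all resting cells. Applying $(*)$ to $v-R$ gives $v\in X_{\tilde\phi}$, and Lemma 2.4(i) applies. ∎

**Proof of Proposition 3.1.** We have $\phi\notin N(B)$, since $\|\mathcal D\phi\|=\|D\phi\|\ne0$. Combine Lemma 2.4(ii) with Lemmas 2.3 and 3.2 if $n=2$, and with Lemma 3.3 if $n\ge3$. ∎

**Corollary 3.4.** *Let $a,b\in H$, $\|b\|\le\|a\|$ and $\eta>0$. There is a viscosity on $[0,1]$, piecewise constant in $t$ and smooth in $x$, such that the solution of (2.1) with $v(0)=a$ satisfies*
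$$\|v(1)-b\|\le\eta,\qquad \sup_t\|v(t)-a\|\le2\|a-b\|+\eta.$$

**Proof.** For nonzero $\phi\in\mathcal S(\mathbb R^n)$, the spaces $\mathbb R\phi+N(B_R)$ decrease to $\mathbb R\phi$ as $R\to\infty$, because $N(\mathbb R^n)=\{0\}$. By Proposition 3.1 and density, the projection onto any line in $H$ is a strong limit of pulses.

We may assume $a\ne0$. Put $a'=\|a\|b/\|b\|$, or $a'=a$ if $b=0$. Consider a shortest circular arc centered at $0$ from $a$ to $a'$, followed by the segment from $a'$ to $b$. This curve stays within $2\|a-b\|$ of $a$.

If the arc has angle $\alpha$, project successively onto $m$ equally spaced lines along it. The norm is multiplied by $\cos^m(\alpha/m)$, which tends to $1$. Then project back and forth between $\mathbb Ra'$ and a line at a small angle $\beta$ to it. Each round trip multiplies the vector by $\cos^2\beta$. In this way we obtain a finite chain $w_0=a,w_1,\dots$ of successive projections. It stays within $\eta/4$ of the curve, has steps of length at most $\eta/4$, and ends within $\eta/4$ of $b$.

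Replace the projections by pulses, so that the new chain stays within $\eta/8$ of the old one. By the spectral theorem, $\|e^{-sA_\nu}w-w\|$ is nondecreasing in $s$. So during each pulse the solution stays within $\eta/2$ of its value at the start of the pulse. Finally, rescale time to $[0,1]$. ∎

**Proof of Theorem 1.1.** (i) The "if" part follows from the energy inequality. For the converse, split $[0,1]$ into $m$ intervals on which $U$ oscillates by at most $\varepsilon$. On each, apply Corollary 3.4 to the endpoint values of $U$, with $\eta=\varepsilon/m$. The solution operators are contractions, so the endpoint errors add up to at most $\varepsilon$, and $\|u-U\|\le5\varepsilon$. Mollify $\nu$ in $t$ and use Lemma 2.1.

(ii) Choose a step function $\tilde U$ with values in $\mathcal S(\mathbb R^n)$ and nonincreasing norm, such that $\|\tilde U-U\|\le\varepsilon$ and $\|\tilde U(0)\|=\|U(0)\|$. Each of its finitely many values $b$ generates a local solution $e_b$ of the Euler equations, which lies in all Sobolev spaces and has constant energy [14]. Fix $m$ so large that these solutions exist on $[0,1/m]$ with $\|e_b-b\|\le\varepsilon$, and that $U$ oscillates by at most $\varepsilon$ on intervals of length $1/m$. Put
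$$L=\max_{b,t}\|De_b(t)\|_\infty,\qquad \eta=\frac{\varepsilon e^{-L-1}}{m+2},\qquad b_i=\tilde U(i/m),\qquad a_{i+1}=e_{b_i}(1/m).$$
Take $a_0\in\mathcal S(\mathbb R^n)$ with $\|a_0\|=\|U(0)\|$ and $\|a_0-U(0)\|\le\eta$. Then $\|b_i\|\le\|a_i\|$ and $\|a_i-b_i\|\le4\varepsilon$.

For small $\delta$, define $w$ and $\nu$ on $[i/m,(i+1)/m]$ in three stages.

1. For time $\delta$, use Corollary 3.4 for $(a_i,b_i,\eta)$, with time rescaled.
2. For time $\delta$, interpolate linearly to $b_i$, with $\nu=\delta$.
3. For the remaining time, follow $e_{b_i}$ at speed $(1-2m\delta)^{-1}$, with $\nu=\delta$.

Then $w$ is continuous and $\|w-U\|\le C\varepsilon$. All spatial Sobolev norms of $w$ are bounded independently of $\delta$. The residual $R$ of Lemma 2.5(iii) is bounded in stage 1, equals $w_t+O(1)$ in stage 2, and is $O(\delta)$ in stage 3. Hence
$$\int_0^1\|R\|\,dt\le m\eta+O(\delta),\qquad \int_0^1\|Dw\|_\infty\,dt\le L+O(\delta).$$
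Fix $\delta$ small. Mollifying $\nu$ in $t$ changes the first integral arbitrarily little, and Lemma 2.5(iii) gives $\|u-w\|\le\varepsilon$. ∎

To prove Theorem 1.2 we must keep the ellipticity ratio fixed. We therefore construct one step that can be repeated at every scale. Fix $\zeta\in\mathcal S(B_1)$ such that $\phi=\Delta\zeta$ has norm $1$. For $0<r\le1$ and $0<\rho<1$, put
$$\phi_r(x)=r^{-n/2}\phi(x/r),\qquad Zv(x)=\rho^{n/2}v(\rho x).$$
The map $Z$ is unitary, $Z\phi_\rho=\phi$, and $\|DZv\|=\rho\|Dv\|$. Since $\phi=-\mathcal D^*\mathcal D\zeta$, every $\phi_r$ is orthogonal to $N(B_1)$.

**Proposition 3.5.** *Let $\eta>0$. For every sufficiently small $\rho$ there are $\delta\in(0,\rho^2]$ and $\nu\ge1$, with $\nu-1\in C_c^\infty(B_1\times(0,\delta))$, such that every solution of (2.1) with $v(0)\in V$ satisfies*
$$\big\|D\big(Zv(\delta+s\rho^2)-\langle v(0),\phi\rangle e^{s\Delta}\phi\big)\big\|\le\eta\|Dv(0)\|,\qquad \tfrac12\le s\le1.\tag{3.1}$$

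**Proof.** Let $P=P_{N(B_1)}$. By Proposition 3.1, the projection $P+\langle\cdot,\phi_r\rangle\phi_r$ is a strong limit of short pulses in $B_1$. The product of these projections for $r=1,\rho^{1/m},\rho^{2/m},\dots,\rho$, applied in this order, is
$$P+\langle\phi,\phi_{\rho^{1/m}}\rangle^m\langle\cdot,\phi\rangle\phi_\rho.$$
The coefficient tends to $1$ as $m\to\infty$, because
$$\langle\phi,\phi_{\rho^{1/m}}\rangle=1-\tfrac12\|\phi-\phi_{\rho^{1/m}}\|^2=1-O(m^{-2}).$$

The set $\mathcal K=\{\mathcal Lv:\|Dv\|\le1\}$ is precompact in $H$, and strong convergence of contractions is uniform on it. We concatenate pulses and use Lemma 2.1 to cut them off smoothly in time. This gives $\delta$ and $\nu$ as in the statement, whose solution operator $S$ over $[0,\delta]$ satisfies
$$\|Sf-Pf-\langle f,\phi\rangle\phi_\rho\|\le\rho\qquad(f\in\mathcal K).\tag{3.2}$$

Normalize $\|Dv(0)\|=1$, and write $v(0)=f+w$ with $f=\mathcal Lv(0)$. The field $w$ is constant in $B_1$, so $\nu\mathcal Dw=\mathcal Dw$ and $\langle w,\phi\rangle=0$. If $w+z(t)$ is the solution with datum $w$, then
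$$\tfrac12\tfrac d{dt}\|z\|^2\le-\|Dz\|^2+\|Dw\|\,\|Dz\|\le\tfrac14\|Dw\|^2.$$
Thus $\|Sw-w\|\le C\rho$. Together with (3.2), this gives
$$v(\delta)=\langle v(0),\phi\rangle\phi_\rho+w+Pf+e,\qquad \|e\|\le C\rho.$$

After time $\delta$ we have $\nu=1$, so $Zv(\delta+s\rho^2)=e^{s\Delta}Zv(\delta)$. For $s\ge\frac12$,
$$\|De^{s\Delta}Z(w+e)\|\le\rho\|Dw\|+\|e\|\le C\rho,$$
$$\|De^{s\Delta}ZPf\|^2\le\int\rho^2|\xi|^2e^{-\rho^2|\xi|^2}|\widehat{Pf}(\xi)|^2\,d\xi.$$
The set $P\mathcal K$ is precompact and independent of $\rho$. So the last integral tends to zero as $\rho\to0$, uniformly in $f\in\mathcal K$. This proves (3.1). ∎

**Proof of Theorem 1.2.** *Step 1: an invariant cone.* Put
$$\theta=\langle e^\Delta\phi,\phi\rangle>0,\qquad M=4\|D\phi\|/\theta,\qquad \mathcal C=\{f\in V:\|Df\|<M\langle f,\phi\rangle\}.$$
The cone $\mathcal C$ is open in $V$ and contains $\phi$. Choose $\eta$ so that
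$$2\eta M\le\min\Big\{\frac{\theta}{2\|D\zeta\|},\ \frac{\|D\phi\|}2\Big\}.$$
Apply Proposition 3.5 with some $\rho\le\frac13$ satisfying $\rho^\sigma\le\theta/2$, and let $K=\max\nu$.

Suppose that $v(0)\in\mathcal C$ and that (3.1) holds with $2\eta$ in place of $\eta$. Write $a=\langle v(0),\phi\rangle$ and $g=Zv(\delta+s\rho^2)$. We have $\langle e^{s\Delta}\phi,\phi\rangle\ge\theta$, and $|\langle f,\phi\rangle|\le\|Df\|\|D\zeta\|$ for $f\in V$. Therefore
$$\langle g,\phi\rangle\ge\tfrac12\theta a\ge\rho^\sigma a,\qquad \|Dg\|\le\tfrac32\|D\phi\|a<M\langle g,\phi\rangle.\tag{3.3}$$
In particular, $g\in\mathcal C$.

*Step 2: iteration.* Put $t_k=-(\delta+\rho^2)\rho^{2k}/(1-\rho^2)$ and
$$\nu_*(x,t)=\nu\big(\rho^{-k}x,\rho^{-2k}(t-t_k)\big)\qquad(t_k\le t<t_{k+1},\ k\ge0).$$
Then $1\le\nu_*\le K$, and $\nu_*$ is $C^\infty$ away from $(0,0)$. Let $u$ solve (2.1) with viscosity $\nu_*$ and $u(t_0)\in\mathcal C$. By scaling and (3.3), $Z^ku(t_k)\in\mathcal C$ for all $k$. Moreover, for $r=\rho^k$ with $k\ge1$,
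$$\langle u(t),\phi_r\rangle\ge r^\sigma\langle u(t_0),\phi\rangle\qquad\text{for }t_k-\tfrac12r^2\le t\le t_k.\tag{3.4}$$
This interval lies in $(-r^2,0)$, since $|t_k|\le r^2/4$. Also, because $\phi=\Delta\zeta$,
$$|\langle u(t),\phi_r\rangle|\le Cr^{j-\frac n2}\int_{B_r}|D^ju(t)|,\qquad j=0,1.$$
This gives (1.6) for $r=\rho^k$, and hence for all small $r$. Take $u(t_0)=\phi$ and rescale parabolically so that $t_0=-1$. This proves the linear assertion of (i).

*Step 3: planar Navier–Stokes flows.* Let $n=2$, and let $\nu$ be the viscosity from Step 1. On $\mathbb R^2\times(0,\delta+\rho^2)$, put
$$\mathcal X(w)=\sup_t\|Dw\|+\|D^2w\|_{L_2}.$$
Testing $w_t+A_\nu w=\mathbb Pf$ with $-\Delta w$ gives
$$\mathcal X(w)\le C_\nu\big(\|Dw(0)\|+\|f\|_{L_2}\big).$$
For a solution $u$ of (1.3), Ladyzhenskaya's inequality and the energy inequality give
$$\|u\cdot\nabla u\|_{L_2}\le\|u\|_{L_4}\|Du\|_{L_4}\le C\|u(0)\|\,\mathcal X(u).$$
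If $\|u(0)\|$ is small, it follows that $\mathcal X(u)\le2C_\nu\|Du(0)\|$, so a smooth solution persists on this interval. The linear solution $v$ with the same datum satisfies
$$\mathcal X(u-v)\le C\|u(0)\|\,\|Du(0)\|.$$
Hence $u$ satisfies (3.1) with $2\eta$ whenever $\|u(0)\|$ is below a fixed threshold.

For $n=2$, the map $Z$ is the Navier–Stokes scaling. It is unitary, and the energy does not increase. The smallness condition therefore holds at every scale, and Step 2 applies.

*Step 4: generic solutions.* Fix $j$ and a finite $p$ as in (ii), an open ball $Q\subset\mathbb R^n\times(-1,0)$ with center $(x_*,t_*)$, and $m\in\mathbb N$. The set
$$F=\{(\nu,u(-1))\in\mathcal N_K\times H:\|D^ju\|_{L_p(Q)}\le m\}$$
is closed, by Lemma 2.1 and Fatou's lemma. We show that it has empty interior.

Approximate a given $\nu\in\mathcal N_K$ by a viscosity that is piecewise constant in $t$. For small $r$, redefine it to be $1$ for $t_*-2r^2<t<t_*-r^2$, and to be
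$$\nu_*\big((x-x_*)/r,\ (t-t_*)/r^2\big)\qquad\text{for }t_*-r^2<t<t_*,$$
where $\nu_*$ is normalized so that $t_0=-1$. This is a small change in $\mathcal N_K$.

Each operator $e^{-sA_\nu}$ is self-adjoint and injective, so it has dense range in $H$. The heat semigroup maps $H$ boundedly onto a dense subspace of $V$. Hence the states $u(t_*-r^2)$ are dense in $V$, and one of them lies in the translated and rescaled open cone $\mathcal C$. For that datum, (1.6) and Hölder's inequality give $D^ju\notin L_p(Q)$.

For the new viscosity, the data with $D^ju\in L_p(Q)$ thus form a proper linear subspace of $H$, whose complement is dense. So $F$ is nowhere dense. Taking the union over $j$, $m$, rational $p$ and rational balls proves (ii). ∎

## 4. Stokes systems in non-divergence form

Now let $n=3$ and $\mathcal D=\operatorname{curl}$. The linear arguments of Section 3, from Corollary 3.4 on, use only Section 2 and Proposition 3.1. What remains is the counterpart of that proposition.

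**Proposition 4.1.** *Let $\mathcal D=\operatorname{curl}$. For every nonzero $\phi\in\mathcal S(B)$, the space $X_\phi$ is attainable in $B$.*

Put $J=\operatorname{curl}\phi$, and fix a closed ball $B'\subset B$ containing $\operatorname{supp}\phi$. We approximate $J$ by a current in one closed wire. Constants below may depend on $\phi$ and $B$, but not on $h$.

**Lemma 4.2.** *For small $h>0$ there is an oriented simple closed polygon $\gamma_h$, within distance $Ch$ of $B'$, with at most $Ch^{-4}$ sides, each of length at most $2h$. Define the vector measure $J_h$ by $\int E\cdot dJ_h=h^3\oint_{\gamma_h}E\cdot dl$. Then:*

*(i) $J_h\to J$ in distributions as $h\to0$;*

*(ii) $|J_h|(B_r(x))\le C(r^3+h^2r)$ for all $x$ and $r$;*

*(iii) any $x,y\in\gamma_h$ are joined in $\gamma_h$ by an arc of length at most $h^{-100}|x-y|$.*

**Proof.** For a face $F$ of the grid $h\mathbb Z^3$, with center $x_F$ and normal $e_i$, put $m_F=\lfloor h^{-2}\phi_i(x_F)\rfloor$. By Stokes' theorem, for smooth $E$,
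$$h^3\sum_Fm_F\oint_{\partial F}E\cdot dl\longrightarrow\int\phi\cdot\operatorname{curl}E=\int J\cdot E.\tag{4.1}$$
In the integer cycle $\sum m_F\partial F$, the net multiplicity of an edge is a sum of two differences of neighboring numbers $m_F$. It is therefore at most $C/h$ in absolute value.

Add every edge of every grid cube meeting $B'$, once in each direction. This does not affect (4.1). We obtain a connected directed multigraph with equal in-degree and out-degree at each vertex. It has an Euler circuit $z_1,\dots,z_L$, where $ch^{-3}\le L\le Ch^{-4}$. Let $q=L^7$, and let $\gamma_h$ be the closed polygon with vertices
$$y_j=z_j+\frac hq(j,j^2,j^3),\qquad 1\le j\le L.$$
Since $|y_j-z_j|\le Ch^{13}$, (4.1) implies (i). Each grid cube meets at most $C/h$ sides, which gives (ii).

Take four distinct indices $i,j,k,l$. The number
$$h^{-3}\det(y_j-y_i,\ y_k-y_i,\ y_l-y_i)$$
is the value at $1/q$ of a cubic polynomial with integer coefficients. The leading coefficient is a nonzero Vandermonde determinant of absolute value less than $q$. By the rational root theorem, the value is nonzero. Hence the determinant has absolute value at least $(h/q)^3\ge ch^{87}$.

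It follows that nonadjacent sides are at distance at least $ch^{87}$, and that the sine of the angle between adjacent sides is at least $ch^{87}$. So $\gamma_h$ is simple. Its length is at most $Ch^{-3}$, and (iii) follows. ∎

**Proof of Proposition 4.1.** Put $a=h^{202}$ and
$$\Omega_h=\{x\in B:\operatorname{dist}(x,\gamma_h)>a\}.$$
We verify the two conditions of Lemma 2.4(i).

*Step 1: approximation of $\phi$.* Let $\tilde J_h$ be the mollification of $J_h$ at radius $a$. It is divergence-free, so $\phi_h=\operatorname{curl}(-\Delta)^{-1}\tilde J_h$ has curl $\tilde J_h$ and lies in $N(\Omega_h)$. Moreover,
$$\|\phi_h-\phi\|^2=\frac1{4\pi}\iint\frac{(\tilde J_h-J)(x)\cdot(\tilde J_h-J)(y)}{|x-y|}\,dx\,dy.\tag{4.2}$$
The field $\tilde J_h$ also satisfies Lemma 4.2(ii), and $|\tilde J_h|\le Ch^2a^{-2}$. Summing over dyadic annuli gives, for $r\le1$,
$$\sup_x\int_{B_r(x)}\frac{|\tilde J_h(y)|}{|x-y|}\,dy\le C\big(r^2+h^2|\log h|\big).$$
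The measures $\tilde J_h$ have bounded mass, are supported in $B$, and converge weakly to $J$. If the kernel in (4.2) is replaced by the continuous kernel $1/\max(|x-y|,r)$, the integral therefore tends to zero. Hence $\limsup_{h\to0}\|\phi_h-\phi\|^2\le Cr^2$ for every $r$, and $\phi_h\to\phi$.

*Step 2: weak limits.* Suppose $v_h\in N(\Omega_h)$ and $v_h\rightharpoonup v$ along a sequence. Let $E\in C_c^\infty(B;\mathbb R^3)$ satisfy $\int J\cdot E=0$. Put
$$E_h=E-c_hJ,\qquad c_h=\frac{\int E\cdot dJ_h}{\int J\cdot dJ_h}.$$
Then $c_h\to0$ and $\oint_{\gamma_h}E_h\cdot dl=0$. So $E_h\cdot dl$ has a single-valued primitive $f$ on $\gamma_h$. By Lemma 4.2(iii),
$$|f(x)-f(y)-E_h(y)\cdot(x-y)|\le Ch^{-200}|x-y|^2\qquad(x,y\in\gamma_h).$$
Extend $f$ by Lemma 2.5(ii). Multiply it by a fixed function in $C_c^\infty(B)$ equal to $1$ near $B'$, and put $G=E_h-Df$. This field is Lipschitz and compactly supported in $B$. It vanishes on $\gamma_h$, and $|G|\le Ch^{-200}a$ within distance $3a$ of $\gamma_h$.

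Let $\chi$ be a Lipschitz cutoff equal to $1$ within distance $2a$ of $\gamma_h$ and to $0$ beyond distance $3a$, with $|D\chi|\le1/a$. Its support has volume at most $Ch^{-3}a^2$. Therefore
$$\|\operatorname{curl}(\chi G)\|\le Ch^{-200}\,h^{-3/2}a=Ch^{1/2}.$$
The field $(1-\chi)G$ is compactly supported in $\Omega_h$, where $\operatorname{curl}v_h=0$. Hence
$$\langle v_h,\operatorname{curl}E_h\rangle=\langle v_h,\operatorname{curl}G\rangle=\langle v_h,\operatorname{curl}(\chi G)\rangle\longrightarrow0.$$
Thus $\langle v,\operatorname{curl}E\rangle=0$ whenever $\int J\cdot E=0$. It follows that $\operatorname{curl}v=tJ$ in $B$ for some $t$, that is, $v\in X_\phi$. ∎

**Proof of Theorem 1.3.** With Proposition 4.1 in place of Proposition 3.1, the proofs of Corollary 3.4, Theorem 1.1(i), Proposition 3.5 and Steps 1, 2 and 4 of Theorem 1.2 apply without change. This gives the assertions about (1.4).

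The map $\operatorname{curl}:\dot V\to H$ is a surjective isometry. Given a solution $v$ of (1.4), define $u(t)\in\dot V$ by $\operatorname{curl}u=v$. Then $D^2u\in L_2$ and $\operatorname{curl}v=-\Delta u$. The fields $u(t)-u(s)$ and $\int_s^t\mathbb P(\nu\Delta u)\,d\tau$ are divergence-free, lie in $L_6+L_2$, and have the same curl. They are therefore equal. So $u$ is a strong solution of (1.2), with $\nabla\pi=(I-\mathbb P)(\nu\Delta u)$. Conversely, the curl of a strong solution solves (1.4). This proves (i).

For (ii), the datum $\phi=\Delta\zeta$ for $v$ corresponds to the datum $-\operatorname{curl}\zeta\in C_c^\infty$ for $u$. The cases $j=1,2$ of (1.7) follow from (1.6) for $v$. The case $j=0$ follows from (3.4) for $v$ and
$$|\langle v(t),\phi_r\rangle|=|\langle u(t),\operatorname{curl}\phi_r\rangle|\le Cr^{-5/2}\int_{B_r}|u(t)|.$$

Finally, by Lemma 2.1, the solution $u\in C_t\dot V$ and its derivative $D^2u\in L_2$ depend continuously on $(\nu,u(-1))$. Step 4 of the proof of Theorem 1.2, with (1.7) in place of (1.6), gives (iii). ∎
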